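\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{On the reversed \v{S}id\'ak inequality for multivariate chi-square
distributions and the zero bias transformation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we prove that the multivariate chi-square distribution with
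$k\geq2$ degrees of freedom is positively upper orthant dependent, whatever the
underlying covariance matrix. This is the reversed form of \v{S}id\'ak's
inequality, which is known to be false for $k=1$. For even $k$ it follows from a
stronger comparison, in the convex order, for Hermitian forms in complex normal
variables. We obtain this comparison by attaching an Euler operator to each form
and counting polynomials. For odd $k$ we add a product inequality for the zero
bias transformations of truncated normal laws. As applications, we prove the
complex version of the Mallat--Zeitouni conjecture on the Karhunen--Lo\`eve
basis and a sharp volumetric form of the complex plank theorem.
\end{abstract}

\noindent{\bf AMS 2020 Subject Classification:} Primary 60E15, 60G15, 62H10

\section{Introduction}

In 1967, \v{S}id\'ak \cite{sidak67} and Khatri \cite{khatri67} showed that every
mean zero normal vector $(X_1,\ldots,X_n)$ satisfies
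\begin{equation}\label{sidak}
\PP(X_1^2\leq c_1,\ldots,X_n^2\leq c_n)\geq\prod_{i=1}^n\PP(X_i^2\leq c_i).
\end{equation}
The bound requires no knowledge of the correlations, and it has become a standard
tool in simultaneous inference. By conditioning, it extends to sums of squares of
independent copies of the vector. A far-reaching generalisation is the Gaussian
correlation inequality, proved by Royen \cite{royen}.

The companion statement, in which each event $\{X_i^2\leq c_i\}$ is replaced by
its complement, has had a more troubled history. Arguments for an arbitrary
covariance matrix were offered by Scott \cite{scott} and Khatri \cite{khatri70},
but they turned out to be faulty, and the statement is in fact false for
$n\geq3$; see Das Gupta et al.\ \cite{dasgupta} and \v{S}id\'ak \cite{sidak75}.
The counterexamples concern a single normal vector. They leave open what happens
for sums of squares, such as the sample variances of correlated measurements.

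\subsection{The multivariate chi-square distribution}

Let $\Sigma$ be an $n\times n$ correlation matrix, possibly singular, and let
$X^{(1)},\ldots,X^{(k)}$ be independent $N(0,\Sigma)$ vectors. Put
$S_i=\sum_{j=1}^k(X_i^{(j)})^2$. The law of $S=(S_1,\ldots,S_n)$, the diagonal of
a Wishart matrix, is the \emph{multivariate chi-square distribution}
$\chi_k^2(\Sigma)$. The \emph{reversed \v{S}id\'ak inequality} is the assertion
that
\begin{equation}\label{rev}
\PP(S_1>c_1,\ldots,S_n>c_n)\geq\prod_{i=1}^n\PP(S_i>c_i),
\qquad c_1,\ldots,c_n\in\R.
\end{equation}
Writing $h(s)=\int_0^\infty\mathbf{1}(h(s)>u)\,\dd u$, we see that (\ref{rev}) is
equivalent to
\begin{equation}\label{revh}
\E\prod_{i=1}^nh_i(S_i)\geq\prod_{i=1}^n\E h_i(S_i)
\quad\text{for all non-decreasing } h_1,\ldots,h_n\geq0.
\end{equation}

To see the failure for $k=1$, let $X_1,X_2,X_3$ be the components of a standard
normal vector $g\in\R^2$ along three lines at mutual angles $\pi/3$. Then
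$\min_i|X_i|\leq|g|/2$. With $c_i=t^2$, the left-hand side of (\ref{rev}) is at
most $\ee^{-2t^2}$, while the right-hand side is $\ee^{-(3/2+o(1))t^2}$ as
$t\to\infty$.

For $n=2$, inequality (\ref{rev}) is equivalent to its lower orthant counterpart.
For larger $n$ it has been proved under structural assumptions on $\Sigma$: a one
factor structure \cite{khatri67}, total positivity \cite{abdel}, \cite{karlin},
or infinite divisibility of $S$ \cite{eisenbaum}. See Edelmann et al.\
\cite{edelmann} for the connection with moment inequalities. For arbitrary
$\Sigma$, inequality (\ref{revh}) is known for special functions $h_i$. Powers
are covered by the strong Gaussian product inequality, recently proved by Ouimet
and Greaves \cite{ouimet}. For $k=2$, integer powers go back to Arias-de-Reyna
\cite{arias}, and the correlation inequality of Barthe and Cordero-Erausquin
\cite{barthe} applies when the functions $\log h_i(|z|^2)$ are subharmonic on
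$\C$. Indicator functions belong to none of these classes. To the best of our
knowledge, the validity of (\ref{rev}) for all $\Sigma$ has not been decided for
any $k\geq2$. Our main result decides it for all of them.

\begin{theorem}\label{main}
Let $k\geq2$ be an integer. Then (\ref{rev}) and (\ref{revh}) hold for
$S\sim\chi_k^2(\Sigma)$, for every $n$ and every correlation matrix $\Sigma$.
\end{theorem}

\subsection{A comparison theorem for complex normal variables}

By a \emph{complex normal vector} we mean the image, under a complex linear map,
of a vector $g$ with density $\pi^{-d}\ee^{-|z|^2}$ on $\C^d$. For even $k$,
Theorem \ref{main} is a special case of the following result.

\begin{theorem}\label{complex}
Let $Q_1,\ldots,Q_n$ be positive semidefinite Hermitian forms evaluated at one
complex normal vector. Let $\tilde Q_1,\ldots,\tilde Q_n$ be independent, with
$\tilde Q_i$ distributed as $Q_i$. For real $c_1,\ldots,c_n$, put
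\[
K=\#\{i:Q_i\leq c_i\},\qquad \tilde K=\#\{i:\tilde Q_i\leq c_i\}.
\]
Then $\E f(K)\geq\E f(\tilde K)$ for every convex function $f$. In particular,
$\PP(K=0)\geq\PP(\tilde K=0)$.
\end{theorem}

Our proof has a parallel in Gaunt's \cite{gaunt} treatment of products of independent
normal variables. There, Stein's identity is applied to one factor at a time,
each factor contributes a copy of the Euler operator $x\frac{\dd}{\dd x}$, and
biasing the product amounts to biasing the factors separately.

When the factors are dependent, their Euler operators do not commute and the
biased law does not factorise. However, the \emph{space of biasing polynomials}
still does. A holomorphic polynomial lies in the upper part of the spectrum of
the Euler operator of a factor exactly when it is divisible by a high power of
that factor, and divisibility does not depend on the covariance matrix. The
dimension of such a space can therefore be computed as if the factors were
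independent, and we show that it gives a lower bound for a probability in the
dependent model.

The fact that highly divisible polynomials are negligible near the divisor is
familiar from the study of partial Bergman kernels; see Shiffman and Zelditch
\cite{shiffman} and Ross and Singer \cite{ross}. We need only an elementary form
of it, which we prove.

\subsection{The role of the zero bias transformation}

Let $W$ have mean zero and variance $\sigma^2\in(0,\infty)$. Following Goldstein
and Reinert \cite{goldstein}, the $W$-zero biased law is that of a variable $W^*$
for which
\begin{equation}\label{zb}
\E Wf(W)=\sigma^2\E f'(W^*)
\end{equation}
for all smooth $f$ with bounded derivative. It has the representation
$W^*=UW^{\square}$, where $W^{\square}$ has the law of $W$ biased by $W^2$, and
$U$ is an independent uniform variable on $(0,1)$. This is the first of the
family of identities in \cite{gaunt}, Proposition 3.2.

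Square biasing turns $\chi_1^2$ into $\chi_3^2$, and the modulus of one
coordinate of a uniform point on the two-dimensional sphere is distributed as
$U$. Consequently, if $W_t$ is a standard normal variable conditioned on having
modulus greater than $t$, then $W_t^*$ is one coordinate of a standard normal
vector in $\R^3$ conditioned on having length greater than $t$. When $k=3$,
Theorem \ref{complex} disposes of two of the three coordinates, and we are left
with a product inequality for the laws of the variables $W_t^*$. These laws have
the following property, which that of $W_t$ lacks when $t>0$.

\begin{definition}\label{subdef}
A probability measure $\mu$ on $\R$ is \emph{subordinate to the normal law}
$\gamma=N(0,1)$ if there is a positive measure $\rho$ with
$\int(1+a^2)\rho(\dd a)<\infty$ such that
\begin{equation}\label{sub}
G_\mu(z)=G_\gamma\big(z-G_\rho(z)\big),\qquad \im z>0,
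\end{equation}
where $G_\mu(z)=\int(z-x)^{-1}\mu(\dd x)$ denotes the Cauchy transform.
\end{definition}

\subsection{Outline of the paper}

Section 2 contains the proof of Theorem \ref{complex}, followed by its
applications to the Karhunen--Lo\`eve basis and to complex planks. In Section 3,
we show that the law of $W_t^*$ is subordinate to the normal law, and we state a
product inequality for subordinate laws. These results are combined in Section 4
to prove Theorem \ref{main}. The product inequality is proved in Appendix A, and
the classical facts that we quote are collected in Appendix B.

\vspace{3mm}

\emph{Notation.} We write $\phi$ for the standard normal density, $\phi_\Sigma$
for the $N(0,\Sigma)$ density, $\HH$ for the open upper half-plane and
$x_+=\max(x,0)$. The uniform probability measure on the unit sphere of $\C^d$ is
denoted by $\omega$.

\section{Euler operators for dependent complex normal variables}

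\subsection{The Euler operator of a Hermitian form}

Let $g$ have density $\pi^{-d}\ee^{-|z|^2}$. Let $\mathcal{P}_m$ be the space of
homogeneous holomorphic polynomials of degree $m$ on $\C^d$, with the inner
product $\langle p,p'\rangle=\E p(g)\overline{p'(g)}$. Its dimension is
$D_m=\binom{m+d-1}{d-1}$. In any orthonormal coordinate system, the monomials
$z^\alpha/\sqrt{\alpha!}$ with $|\alpha|=m$ form an orthonormal basis.

For a unit vector $\theta$, let
$e_\theta(z)=(\sum_a\bar\theta_az_a)^m/\sqrt{m!}$. This polynomial has norm one,
and $\langle p,e_\theta\rangle=\sqrt{m!}\,p(\theta)$. Since
$\E|g|^{2m}=m!\,D_m$, integration in polar coordinates gives
\begin{equation}\label{resolution}
\int|\langle p,e_\theta\rangle|^2\,\omega(\dd\theta)=\frac{\|p\|^2}{D_m},
\qquad p\in\mathcal{P}_m.
\end{equation}

Any positive semidefinite Hermitian form on $\C^d$ can be written as
\[
q(z)=\sum_{a\in B}\lambda_a|\ell_a(z)|^2,
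\]
where $\lambda_a>0$ and the linear forms $\ell_a$ are orthonormal. By the complex
form of Stein's identity, the adjoint of multiplication by $\ell_a$ is the
derivative $\partial_a$ in the corresponding unit direction. We define the
\emph{Euler operator of $q$} by
\[
T_q=\sum_{a\in B}\lambda_a\ell_a\partial_a .
\]
For $\epsilon>0$, let $V_m(q,\epsilon)$ be the span of the eigenvectors of $T_q$
in $\mathcal{P}_m$ whose eigenvalue exceeds $m\epsilon$. The first part of the
next lemma describes this space without reference to the inner product.

\begin{lemma}\label{euler}
(i) The space $V_m(q,\epsilon)$ is spanned by the polynomials
$p\prod_{a\in B}\ell_a^{\alpha_a}$ of degree $m$ for which $p$ is homogeneous and
$\sum_{a\in B}\lambda_a\alpha_a>m\epsilon$.

(ii) If $|\theta|=1$ and $q(\theta)<\epsilon$, then the norm of the orthogonal
projection of $e_\theta$ onto $V_m(q,\epsilon)$ tends to zero as $m\to\infty$.
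\end{lemma}

\begin{proof}
Choose orthonormal coordinates with $z_a=\ell_a(z)$ for $a\in B$. The monomial
$z^\alpha$ is an eigenvector of $T_q$ with eigenvalue
$\sum_{a\in B}\lambda_a\alpha_a$. Multiplying it by another monomial cannot
decrease the eigenvalue, and (i) follows.

The squared modulus of the coefficient of $z^\alpha/\sqrt{\alpha!}$ in $e_\theta$
is $\frac{m!}{\alpha!}\prod_a|\theta_a|^{2\alpha_a}$. Hence the squared norm in
(ii) equals $\PP(\sum_{a\in B}\lambda_aM_a>m\epsilon)$, where $(M_a)$ is
multinomial with $m$ trials and cell probabilities $|\theta_a|^2$. By the law of
large numbers, $m^{-1}\sum_{a\in B}\lambda_aM_a\to q(\theta)$ in probability,
which proves (ii).
\end{proof}

We now impose the conditions arising from several forms at once. Fix an integer
$r\geq1$ and let $b_i=(1,i,\ldots,i^{r-1})\in\R^r$ for $i=1,\ldots,n$. Any $j$ of
these vectors span a space of dimension $\min(j,r)$. Given forms $q_1,\ldots,q_n$
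and numbers $\epsilon_1,\ldots,\epsilon_n>0$, define
\begin{equation}\label{Vdef}
\mathcal{V}_m=\big\{p=(p_1,\ldots,p_r)\in\mathcal{P}_m^r:\
b_i\cdot p\in V_m(q_i,\epsilon_i)\text{ for }i=1,\ldots,n\big\}.
\end{equation}

\begin{lemma}\label{count}
We have
\begin{equation}\label{countineq}
\limsup_{m\to\infty}\frac{\dim\mathcal{V}_m}{D_m}\leq
\int\big(r-\#\{i:q_i(\theta)<\epsilon_i\}\big)_+\,\omega(\dd\theta).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Pi_m$ be the orthogonal projection of $\mathcal{P}_m^r$ onto
$\mathcal{V}_m$. For an orthonormal basis $u_1,\ldots,u_r$ of $\R^r$, put
\[
\kappa_m(\theta)=\sum_{j=1}^r\|\Pi_m(e_\theta u_j)\|^2 .
\]
Each of the $r$ terms is at most one. If $(p^l)$ is an orthonormal basis of
$\mathcal{V}_m$, then
$\kappa_m(\theta)=\sum_{l}\sum_{j}|\langle p_j^l,e_\theta\rangle|^2$. Thus
$\kappa_m(\theta)$ does not depend on the choice of the $u_j$, and
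(\ref{resolution}) gives $\int\kappa_m\,\dd\omega=\dim\mathcal{V}_m/D_m$.

Fix $\theta$ and let $I=\{i:q_i(\theta)<\epsilon_i\}$. Let $P_{i,m}$ be the
orthogonal projection onto $V_m(q_i,\epsilon_i)$. For $p\in\mathcal{V}_m$,
\[
|\langle p,e_\theta b_i\rangle|=|\langle b_i\cdot p,P_{i,m}e_\theta\rangle|
\leq|b_i|\,\|p\|\,\|P_{i,m}e_\theta\|.
\]
By Lemma \ref{euler} (ii), it follows that $\|\Pi_m(e_\theta b_i)\|\to0$ for
$i\in I$. By linearity, $\|\Pi_m(e_\theta u)\|\to0$ for every $u$ in the span of
$\{b_i:i\in I\}$. Choosing $\min(|I|,r)$ of the $u_j$ in this span, we obtain
$\limsup_m\kappa_m(\theta)\leq(r-|I|)_+$. Fatou's lemma, applied to
$r-\kappa_m$, completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{complex}}

An index $i$ for which $\PP(Q_i\leq c_i)$ is $0$ or $1$ adds the same constant to
$K$ and $\tilde K$, and can be discarded. We may therefore suppose that $c_i>0$,
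that each $Q_i$ has a continuous law, and that $n\geq2$. On $\{0,\ldots,n\}$, a
convex function is the sum of an affine function and a non-negative combination
of the functions $x\mapsto(r-x)_+$, $r=1,\ldots,n$. As $\E K=\E\tilde K$, it
suffices to show that
\begin{equation}\label{goal}
\E(r-K)_+\geq\E(r-\tilde K)_+,\qquad r=1,\ldots,n.
\end{equation}

Diagonalising each form separately, we can write
$Q_i=\sum_{a\in B_i}\lambda_a|Z_a|^2$ with $\lambda_a>0$. Here $B_1,\ldots,B_n$
partition a set $\{1,\ldots,d\}$, the vector $(Z_1,\ldots,Z_d)$ is complex
normal, and within each block $B_i$ the variables $Z_a$ are independent and
standard. Replace $Z_a$ by $\sqrt{1-\delta}\,Z_a+\sqrt{\delta}\,Z_a'$, where the
$Z_a'$ are new independent standard complex normal variables. This preserves the
law of each $Q_i$ and makes the covariance matrix nonsingular. Moreover, the new
count converges almost surely to $K$ as $\delta\to0$. We may thus assume that
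$Z_a=\ell_a(g)$, where $\ell_1,\ldots,\ell_d$ is a basis of the linear forms on
$\C^d$ that is orthonormal within each block. Let
$q_i=\sum_{a\in B_i}\lambda_a|\ell_a|^2$, so that $Q_i=q_i(g)$.

The polynomials $\ell^\alpha=\prod_{a=1}^d\ell_a^{\alpha_a}$ with $|\alpha|=m$
form a basis of $\mathcal{P}_m$, which is in general not orthogonal. Write
$L_i(x)=\sum_{a\in B_i}\lambda_ax_a$. By Lemma \ref{euler} (i), the space
$V_m(q_i,\epsilon_i)$ is spanned by those $\ell^\alpha$ for which
$L_i(\alpha)>m\epsilon_i$. Therefore $p=\sum_\alpha\ell^\alpha v_\alpha$, where
$v_\alpha\in\C^r$, belongs to $\mathcal{V}_m$ if and only if
$b_i\cdot v_\alpha=0$ whenever $L_i(\alpha)\leq m\epsilon_i$. It follows that
\[
\dim\mathcal{V}_m=\sum_{|\alpha|=m}
\big(r-\#\{i:L_i(\alpha/m)\leq\epsilon_i\}\big)_+ .
\]

If $\alpha$ is chosen uniformly among the $D_m$ multi-indices of degree $m$, then
$\alpha/m$ converges in law to a uniform point $Y$ of the simplex
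$\{y\geq0:\sum_ay_a=1\}$. Since $n\geq2$, the form $L_i$ is not constant on the
simplex, so $L_i(Y)$ has a continuous law. This is also the law of $q_i$ under
$\omega$. Lemma \ref{count} now gives
\begin{equation}\label{sphere}
\E\big(r-\#\{i:L_i(Y)\leq\epsilon_i\}\big)_+\leq
\int\big(r-\#\{i:q_i(\theta)\leq\epsilon_i\}\big)_+\,\omega(\dd\theta).
\end{equation}

Finally, let $R$ have the $\mathrm{Gamma}(d,1)$ law and be independent of $Y$ and
of $\theta\sim\omega$. Then $\sqrt R\,\theta$ is distributed as $g$, while the
variables $RY_a$ are independent standard exponentials. Hence $(Rq_i(\theta))_i$
has the law of $(Q_i)_i$, and $(RL_i(Y))_i$ has the law of $(\tilde Q_i)_i$.
Taking $\epsilon_i=c_i/R$ in (\ref{sphere}) and averaging over $R$ yields
(\ref{goal}). The last assertion of the theorem is the case $r=1$.
\hfill$\square$

\subsection{Applications}

Suppose that a normal vector is expanded in an orthonormal basis and that, after
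it has been observed, its $r$ smallest coefficients are discarded. Mallat and
Zeitouni \cite{mallat} conjectured, for real vectors, that the mean square error
is least in a Karhunen--Lo\`eve basis, that is, in an eigenbasis of the
covariance matrix. They proved this when a single coefficient is kept, and Litvak
and Tikhomirov \cite{litvak} proved it in general up to an absolute constant
factor.

It was observed in \cite{mallat} that the conjecture would follow, by
majorisation, from a comparison with independent coordinates. That comparison is
false for real vectors. For complex vectors it is supplied by Theorem
\ref{complex}.

\begin{corollary}\label{mz}
Let $Z$ be a complex normal vector in $\C^n$ and let $1\leq r\leq n$. Among all
orthonormal bases $u_1,\ldots,u_n$ of $\C^n$, the error
\[
\E\min_{|I|=r}\sum_{i\in I}|\langle Z,u_i\rangle|^2
\]
is minimised by any eigenbasis of the covariance matrix of $Z$.
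\end{corollary}

\begin{proof}
For $x_1,\ldots,x_n\geq0$,
\[
\min_{|I|=r}\sum_{i\in I}x_i=\int_0^\infty\big(r-\#\{i:x_i\leq t\}\big)_+\,\dd t.
\]
Let $E_1,\ldots,E_n$ be independent standard exponential variables, and put
$F(s)=\E\min_{|I|=r}\sum_{i\in I}s_iE_i$. By Theorem \ref{complex}, the error is
at least $F(s)$, where $s_i=\E|\langle Z,u_i\rangle|^2$. The vector $s$ is the
image of the vector $\lambda$ of eigenvalues under a doubly stochastic matrix,
and is therefore a convex combination of permutations of $\lambda$. As $F$ is
concave and symmetric, $F(s)\geq F(\lambda)$. In an eigenbasis the coefficients
are independent, and the error equals $F(\lambda)$.
\end{proof}

Ball's complex plank theorem \cite{ball} states that, for unit vectors
$v_1,\ldots,v_n$ and weights with $\sum_i\epsilon_i\leq1$, some unit vector
$\theta$ satisfies $|\langle\theta,v_i\rangle|^2\geq\epsilon_i$ for all $i$.
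Lemma \ref{count} gives the sharp lower bound for the measure of the set of such
$\theta$, from which Ball's theorem follows by compactness.

\begin{corollary}\label{plank}
Let $v_1,\ldots,v_n$ be unit vectors in $\C^d$, and let $\epsilon_i>0$ satisfy
$\sum_i\epsilon_i<1$. Then
\[
\omega\big\{\theta:|\langle\theta,v_i\rangle|^2\geq\epsilon_i
\text{ for all }i\big\}\geq\bigg(1-\sum_{i=1}^n\epsilon_i\bigg)^{d-1},
\]
with equality when the $v_i$ are orthonormal.
\end{corollary}

\begin{proof}
Take $r=1$ and $q_i=|\ell_i|^2$ in (\ref{Vdef}), where
$\ell_i(z)=\langle z,v_i\rangle$, and let $m_i=\lfloor m\epsilon_i\rfloor+1$. By
Lemma \ref{euler} (i), for large $m$ the space $\mathcal{V}_m$ contains
$\ell_1^{m_1}\cdots\ell_n^{m_n}\mathcal{P}_{m-\sum_im_i}$. Since
$D_{m-\sum_im_i}/D_m\to(1-\sum_i\epsilon_i)^{d-1}$, the inequality follows from
(\ref{countineq}). For orthonormal $v_i$, the variables
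$|\langle\theta,v_i\rangle|^2$ are coordinates of a uniform point of the simplex,
which gives equality.
\end{proof}

\section{The zero bias transformation of a truncated normal law}

For $t\geq0$, let $W_t$ have the standard normal law conditioned on
$\{|x|>t\}$. Put
\[
\pi_t=\int_{|x|>t}\phi(x)\,\dd x,\qquad
\beta_t=\int_{|x|>t}x^2\phi(x)\,\dd x=2t\phi(t)+\pi_t,
\]
so that $\sigma_t^2=\E W_t^2=\beta_t/\pi_t$. The density of $W_t^*$ is
$\sigma_t^{-2}\E[W_t\mathbf{1}(W_t>x)]$ (see \cite{goldstein}), which equals
\begin{equation}\label{flat}
p_t(x)=\beta_t^{-1}\phi\big(\max(|x|,t)\big).
\end{equation}
In particular, $p_0=\phi$. To prove subordination, we show that the Cauchy
transforms of these densities satisfy a Loewner equation. For the general theory
of Loewner chains of Cauchy transforms, see Franz et al.\ \cite{franz}.

\begin{proposition}\label{zerosub}
For every $t\geq0$, the law of $W_t^*$ is subordinate to the normal law.
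\end{proposition}

\begin{proof}
Let $G_t$ be the Cauchy transform of $p_t$. For $t>0$, let $U_t$ be uniform on
$(-t,t)$, and define, for $w\in\C\setminus[0,\infty)$,
\[
A_t(w)=\E\frac{U_t^2}{w-U_t^2},\qquad B_t(w)=\E\frac{W_t^2}{w-W_t^2}.
\]
By symmetry, the Cauchy transforms of the laws of $U_t$ and $W_t$ are
\[
G_{U_t}(z)=\frac{1+A_t(z^2)}{z},\qquad G_{W_t}(z)=\frac{1+B_t(z^2)}{z}.
\]
Taking $f(x)=(z-x)^{-1}$ in (\ref{zb}) gives
\begin{equation}\label{dz}
-\sigma_t^2G_t'(z)=\E\frac{W_t}{z-W_t}=B_t(z^2).
\end{equation}
From (\ref{flat}) we have $\partial_t(\beta_tG_t)=-2t^2\phi(t)G_{U_t}$ and
$\beta_t'=-2t^2\phi(t)$, and also $\beta_tG_t=2t\phi(t)G_{U_t}+\pi_tG_{W_t}$.
Writing $h(t)=2t^2\phi(t)/\beta_t$, we deduce that
\begin{equation}\label{dt}
\partial_tG_t=h(t)(G_t-G_{U_t})=\frac{h(t)}{\sigma_t^2}(G_{W_t}-G_{U_t})
=\frac{h(t)}{\sigma_t^2}\cdot\frac{B_t(z^2)-A_t(z^2)}{z}.
\end{equation}

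We next examine the ratio $A_t/B_t$. Let $w\in\HH$ and
$\vartheta=\arg(w-t^2)\in(0,\pi)$. Since $U_t^2<t^2<W_t^2$, we have
$\arg A_t(w)\in(-\vartheta,0)$ and $\arg B_t(w)\in(-\pi,-\vartheta)$. On
$(-\infty,0)$ both functions are negative, and both tend to $-1$ as
$w\uparrow0$. Hence $A_t/B_t$ is analytic on $\C\setminus[0,\infty)$, maps $\HH$
into $\HH$, and is positive on $(-\infty,0)$ with limit $1$ at the origin. By
(\ref{stieltjes}) and monotone convergence, there are $a_t\geq0$ and a positive
measure $\tau_t$ on $(0,\infty)$ such that
\[
\frac{A_t(w)}{B_t(w)}=a_t+\int\frac{\tau_t(\dd s)}{s-w},\qquad
a_t+\int\frac{\tau_t(\dd s)}{s}=1.
\]
Combining this with (\ref{dz}) and (\ref{dt}), we obtain $\partial_tG_t=v_tG_t'$
on $\HH$, where
\[
v_t(z)=\frac{h(t)}{z}\bigg(\frac{A_t(z^2)}{B_t(z^2)}-1\bigg)
=\frac{h(t)}{2}\int\bigg(\frac{1}{\sqrt s-z}+\frac{1}{-\sqrt s-z}\bigg)
\frac{\tau_t(\dd s)}{s}.
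\]
Consequently,
\begin{equation}\label{vprop}
\im v_t(z)\geq0,\qquad |v_t(z)|\leq\frac{h(t)}{\im z},\qquad
v_t(-\bar z)=-\overline{v_t(z)}.
\end{equation}
With $v_0=0$, the function $v_t(z)$ is continuous on $[0,\infty)\times\HH$ and
analytic in $z$.

Now fix $t>0$ and solve $\frac{\dd}{\dd s}\zeta_s=v_{t-s}(\zeta_s)$ with
$\zeta_0=z\in\HH$. By (\ref{vprop}), $\im\zeta_s$ is non-decreasing, the solution
exists on $[0,t]$, and $|\zeta_t-z|\leq(\im z)^{-1}\int_0^th$. The solution is
analytic in $z$. By Appendix B.1 and the symmetry in (\ref{vprop}), we have
$\zeta_t=z-G_\rho(z)$ for a finite symmetric positive measure $\rho$. Since
$G_{t-s}(\zeta_s)$ is constant in $s$, it follows that
$G_t(z)=G_0(\zeta_t)=G_\gamma(z-G_\rho(z))$, which is (\ref{sub}).

It remains to show that $\rho$ has a finite second moment. At $z=\ii y$ we have
$\zeta_t=\ii\eta$, where $\eta=y+\int y(y^2+a^2)^{-1}\rho(\dd a)=y+O(y^{-1})$ as
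$y\to\infty$. A symmetric law $\mu$ with variance $m_2$ and finite fourth moment
satisfies $1/(\ii G_\mu(\ii y))=y+m_2/y+O(y^{-3})$. Applying this to both sides
of $G_t(\ii y)=G_\gamma(\ii\eta)$ gives
\[
\int\frac{y^2}{y^2+a^2}\,\rho(\dd a)=\E(W_t^*)^2-1+O(y^{-2}).
\]
Thus $\rho(\R)=\E(W_t^*)^2-1$ and
$\int a^2y^2(y^2+a^2)^{-1}\rho(\dd a)=O(1)$. Monotone convergence completes the
proof.
\end{proof}

The reason for our interest in subordinate laws is the following product
inequality, whose proof is given in Appendix A.

\begin{theorem}\label{product}
Let $X\sim N(0,\Sigma)$, where $\Sigma$ is a nonsingular correlation matrix.
Suppose that, for each $i$, the measure $f_i(x)\phi(x)\,\dd x$ is a probability
measure subordinate to the normal law. Then $\E\prod_{i=1}^nf_i(X_i)\geq1$.
\end{theorem}

\begin{remark}\label{credit}
For $\rho=w\delta_0$, the corresponding function is
$f(x)=\exp(w-w^2/(2x^2))$. For $\alpha>0$, the function $|x|^\alpha$ is a
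positive mixture of these. So the case of a single atom at the origin gives the
strong Gaussian product inequality, which is due to Ouimet and Greaves
\cite{ouimet}, and we claim no novelty for that case. The use of the
Euler--Jacobi formula for product inequalities comes from the solution of the
polarization problem by Mart\'inez and Ortega-Moreno \cite{martinez}. The change
of variables in Appendix A is a multivariate form of Boole's transformation; see
Aomoto and Forrester \cite{aomoto}, and Sabot et al.\ \cite{sabot} for a related
family of laws. What we need here is the extension to an arbitrary $\rho$.
\end{remark}

\section{The reversed \v{S}id\'ak inequality for general $k$}

We now have all the ingredients for the main result.

\vspace{3mm}

\noindent\emph{Proof of Theorem \ref{main}.} Suppose first that $k=2$. The vector
$Z=(X^{(1)}+\ii X^{(2)})/\sqrt2$ is complex normal, and $S_i=2|Z_i|^2$. Theorem
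\ref{complex} gives
\begin{equation}\label{k2}
\PP(S_1>c_1,\ldots,S_n>c_n)\geq\prod_{i=1}^n\ee^{-(c_i)_+/2},
\end{equation}
which is (\ref{rev}).

Next, let $k=3$. We may assume that $c_i=t_i^2$ with $t_i\geq0$. Conditioning on
$X=X^{(3)}$ and applying (\ref{k2}) to the other two vectors, we obtain
\begin{equation}\label{k3}
\PP(S_1>c_1,\ldots,S_n>c_n)\geq\E\prod_{i=1}^n\ee^{-(t_i^2-X_i^2)_+/2}.
\end{equation}
By (\ref{flat}),
\[
\ee^{-(t^2-x^2)_+/2}\phi(x)=\beta_tp_t(x),
\]
and integrating this identity shows that $\beta_{t_i}=\PP(S_i>c_i)$. By
Proposition \ref{zerosub}, the functions
$f_i(x)=\beta_{t_i}^{-1}\ee^{-(t_i^2-x^2)_+/2}$ satisfy the hypothesis of Theorem
\ref{product}. Hence the right-hand side of (\ref{k3}) is at least
$\prod_i\beta_{t_i}$ when $\Sigma$ is nonsingular. The $f_i$ are bounded and
continuous, so the same bound holds for singular $\Sigma$ by approximation.

Finally, suppose that the theorem holds for $k'$ and $k''$, and write
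$S=S'+S''$ with independent $S'\sim\chi_{k'}^2(\Sigma)$ and
$S''\sim\chi_{k''}^2(\Sigma)$. The functions $h_i(s)=\PP(S_i'>c_i-s)$ are
non-negative and non-decreasing. Applying (\ref{rev}) to $S'$ and then
(\ref{revh}) to $S''$ gives
\[
\PP(S_1>c_1,\ldots,S_n>c_n)\geq\E\prod_{i=1}^nh_i(S_i'')
\geq\prod_{i=1}^n\E h_i(S_i'')=\prod_{i=1}^n\PP(S_i>c_i).
\]
Every integer $k\geq2$ is a sum of twos and threes, and so the proof is complete.
\hfill$\square$

\begin{remark}
For $t>0$, the density of $W_t$ has jumps, so its Cauchy transform is unbounded
on $\HH$, whereas $G_\gamma$ is bounded. The law of $W_t$ is therefore not
subordinate to the normal law, in agreement with the failure of (\ref{rev}) for
$k=1$. One application of the zero bias transformation removes this obstruction.
\end{remark}

\begin{remark}
For even $k$, each $S_i$ is a Hermitian form in a complex normal vector, so the
full convex order comparison of Theorem \ref{complex} holds for
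$\chi_k^2(\Sigma)$. We have not obtained this stronger statement for odd
$k\geq3$. Also, Corollary \ref{mz} concerns complex vectors only, and does not
settle the original real conjecture of \cite{mallat}.
\end{remark}

\appendix

\section{Proof of Theorem \ref{product}}

Let $\mu_i(\dd x)=f_i(x)\phi(x)\,\dd x$, let $\rho_i$ be the associated measure
in (\ref{sub}), and put $\mu=\mu_1\otimes\cdots\otimes\mu_n$. The function
\[
\Lambda(x)=\log\phi_\Sigma(x)-\sum_{i=1}^n\log\phi(x_i)
\]
is a polynomial of degree at most two, and
$\E\prod_if_i(X_i)=\int\ee^\Lambda\,\dd\mu$. By (\ref{gibbs}), it is enough to
find a probability measure $\nu$ with finite second moments whose relative
entropy satisfies
\begin{equation}\label{entropy}
H(\nu\,|\,\mu)\leq\int\Lambda\,\dd\nu.
\end{equation}
We first construct $\nu$ when the $\rho_i$ have finite support.

\begin{lemma}\label{atomic}
Suppose that each $\rho_i$ has finite support. Then there is a probability
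measure $\nu$ that satisfies (\ref{entropy}), and for which $\int|x|^4\nu(\dd x)$
is bounded in terms only of $\Sigma$ and of an upper bound for
$\sum_i\int(1+a^2)\rho_i(\dd a)$.
\end{lemma}

\begin{proof}
Let $\rho_i$ have $d_i$ atoms $a$, with masses $w_{ia}>0$. For $x\in\R^n$ such
that no $x_i$ is an atom of $\rho_i$, define
\[
u_{ia}=\frac{w_{ia}}{x_i-a},\qquad y_i=\sum_au_{ia}=G_{\rho_i}(x_i),\qquad
\Xi(x)=x-\Sigma y.
\]
The function $-\im G_\gamma$ is bounded on $\HH$ and extends continuously to
$\R$ with values $\pi\phi$. Stieltjes inversion in (\ref{sub}) therefore shows
that $\mu$ has density $\prod_i\phi(x_i-y_i)$.

The hyperplanes $x_i=a$ divide $\R^n$ into $\prod_i(d_i+1)$ open boxes. Fix
$\xi\in\R^n$. The solutions of $\Xi(x)=\xi$ are the critical points of
\[
\tfrac12(x-\xi)^T\Sigma^{-1}(x-\xi)-\sum_{i,a}w_{ia}\log|x_i-a|.
\]
On each box this function is strictly convex and tends to $+\infty$ at the
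boundary and at infinity, so it has exactly one critical point there. The
Jacobian of $\Xi$ is $J(x)=\det(I+\Sigma\Delta)>0$, where $\Delta$ is the
diagonal matrix with entries $\sum_aw_{ia}(x_i-a)^{-2}$. Thus $\Xi$ maps each box
diffeomorphically onto $\R^n$.

Let $r_i(x_i)=\prod_a(x_i-a)$, and consider the polynomials
\[
P_i(x)=r_i(x_i)\big[(\Sigma^{-1}(x-\xi))_i-y_i\big],\qquad i=1,\ldots,n,
\]
of degrees $d_i+1$. Their leading forms are $x_i^{d_i}(\Sigma^{-1}x)_i$. At a
common complex zero of these forms we have $\sum_i\bar x_i(\Sigma^{-1}x)_i=0$,
and so $x=0$. By B\'ezout's theorem, the $\prod_i(d_i+1)$ real solutions of
$\Xi(x)=\xi$ are therefore all the common zeros of the $P_i$. At these points the
Jacobian of $(P_1,\ldots,P_n)$ is $J(x)\prod_ir_i(x_i)/\det\Sigma\neq0$. The
Euler--Jacobi formula (\ref{ej}) now gives
\begin{equation}\label{vanish}
\sum_{\Xi(x)=\xi}\frac{u_{ia}}{J(x)}=0,\qquad
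\sum_{\Xi(x)=\xi}\frac{u_{ia}u_{jb}}{J(x)}=0\quad\text{for }(i,a)\neq(j,b),
\end{equation}
because each numerator, multiplied by $\prod_lr_l(x_l)$, is a polynomial of
degree less than $\sum_ld_l$.

We claim that $M(\xi)=\sum_{\Xi(x)=\xi}1/J(x)$ does not depend on $\xi$. Given
$\xi$ and $\xi'$, introduce a new variable $s$, replace $\xi$ by
$\xi+s(\xi'-\xi)$ in the $P_i$, and add the polynomial $s(s-1)$. The enlarged
system again satisfies the hypotheses of (\ref{ej}), and its Jacobian acquires
the factor $2s-1$. The numerator $\prod_lr_l(x_l)$ now has admissible degree, and
(\ref{ej}) reads $M(\xi')-M(\xi)=0$. Moreover, the constant $M$ is at least one,
since $J(x)\to1$ when all the coordinates of $x$ tend to $+\infty$.

By a change of variables on each box,
\[
\nu(\dd x)=M^{-1}\phi_\Sigma(\Xi(x))\,\dd x
\]
is a probability measure. Under $\nu$, the vector $\xi=\Xi(x)$ has the
$N(0,\Sigma)$ law and, given $\xi$, each preimage $x$ has probability
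$1/(MJ(x))$. By (\ref{vanish}), the variables $u_{ia}$ are centred and mutually
orthogonal given $\xi$. Multiplying the equation $(\Sigma y)_i=x_i-\xi_i$ by
$u_{ia}$, we get
\begin{equation}\label{mult}
u_{ia}(\Sigma y)_i=w_{ia}+(a-\xi_i)u_{ia}.
\end{equation}
As $\Sigma_{ii}=1$, taking conditional expectations gives
$\E_\nu[u_{ia}^2\,|\,\xi]=w_{ia}$. In particular, the $y_i$ are square integrable
and $\E_\nu y_iy_j=0$ for $i\neq j$. Summing (\ref{mult}) over $(i,a)$, squaring
and taking expectations, we find that
\[
\E_\nu(y^T\Sigma y)^2=\bigg(\sum_{i,a}w_{ia}\bigg)^2+\sum_{i,a}w_{ia}(a^2+1).
\]
Since $x=\xi+\Sigma y$, this gives the required bound on the fourth moment.

Finally, expanding the exponents of $\phi_\Sigma(x-\Sigma y)$ and
$\prod_i\phi(x_i-y_i)$ gives
\[
\log\frac{\dd\nu}{\dd\mu}(x)=\Lambda(x)-\frac12\sum_{i\neq j}\Sigma_{ij}y_iy_j-\log M.
\]
Hence $H(\nu\,|\,\mu)=\int\Lambda\,\dd\nu-\log M$, and (\ref{entropy}) follows.
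\end{proof}

\noindent\emph{Proof of Theorem \ref{product}.} Let $\rho_{i,m}$ be the image of
$\rho_i$ under rounding towards zero to the finite grid
$m^{-1}\mathbb{Z}\cap[-m,m]$. This does not increase
$\int(1+a^2)\rho_i(\dd a)$, and $G_{\rho_{i,m}}\to G_{\rho_i}$ pointwise on
$\HH$. By Appendix B.1, the function $G_\gamma(z-G_{\rho_{i,m}}(z))$ is the
Cauchy transform of a probability measure $\mu_{i,m}$, and $\mu_{i,m}\to\mu_i$
weakly.

Let $\nu_m$ be the measure given by Lemma \ref{atomic} for
$\mu^{(m)}=\mu_{1,m}\otimes\cdots\otimes\mu_{n,m}$. The fourth moments of the
$\nu_m$ are bounded. Along a subsequence, therefore, $\nu_m$ converges weakly to
some $\nu$ with finite fourth moment, and
$\int\Lambda\,\dd\nu_m\to\int\Lambda\,\dd\nu$. By the lower semicontinuity of
relative entropy, along this subsequence,
\[
H(\nu\,|\,\mu)\leq\liminf_mH(\nu_m\,|\,\mu^{(m)})\leq\int\Lambda\,\dd\nu,
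\]
which is (\ref{entropy}). \hfill$\square$

\section{Some classical results}

\subsection{Cauchy transforms}

The following facts can be found in Akhiezer \cite{akhiezer}, Chapter 3, and
Schilling et al.\ \cite{schilling}, Chapters 6 and 7.

Let $G$ be analytic on $\HH$, with $\im G\leq0$ and
$\sup_{y\geq1}y|G(\ii y)|<\infty$. Then $G=G_\rho$ for a unique finite positive
measure $\rho$, whose mass is $\lim_{y\to\infty}\ii yG(\ii y)$. The measure is
the weak limit of $-\pi^{-1}\im G(x+\ii y)\,\dd x$ as $y\downarrow0$ (Stieltjes
inversion). By this uniqueness and Helly's theorem, probability measures $\mu_m$
converge weakly to a probability measure $\mu$ whenever $G_{\mu_m}\to G_\mu$
pointwise on $\HH$.

Let $F$ be analytic on $\C\setminus[0,\infty)$ and non-negative on $(-\infty,0)$,
with $\im F\geq0$ on $\HH$. Then, for some $a\geq0$ and some positive measure
$\tau$,
\begin{equation}\label{stieltjes}
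F(w)=a+\int_{[0,\infty)}\frac{\tau(\dd s)}{s-w}.
\end{equation}

\subsection{The Euler--Jacobi formula}

Let $P_1,\ldots,P_n$ be polynomials on $\C^n$ of degrees $e_1,\ldots,e_n\geq1$,
whose leading homogeneous parts have no common zero other than the origin. Then
the $P_i$ have $e_1\cdots e_n$ common zeros, counted with multiplicity. If
$\det(\partial P_i/\partial x_j)$ vanishes at none of them, then
\begin{equation}\label{ej}
\sum_{P_1(x)=\cdots=P_n(x)=0}\frac{h(x)}{\det(\partial P_i/\partial x_j)(x)}=0
\end{equation}
for every polynomial $h$ of degree less than $\sum_i(e_i-1)$. See Griffiths and
Harris \cite{griffiths}, Chapter 5.

\subsection{Relative entropy}

For probability measures on $\R^n$, let
$H(\nu\,|\,\mu)=\int\log\frac{\dd\nu}{\dd\mu}\,\dd\nu$ if $\nu\ll\mu$, and
$H(\nu\,|\,\mu)=\infty$ otherwise. This functional is jointly lower
semicontinuous in $(\nu,\mu)$ under weak convergence (Dupuis and Ellis
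\cite{dupuis}, Lemma 1.4.3). For any $\nu$-integrable $\Lambda$, Jensen's
inequality gives
\begin{equation}\label{gibbs}
\log\int\ee^\Lambda\,\dd\mu\geq\int\Lambda\,\dd\nu-H(\nu\,|\,\mu).
\end{equation}

\end{document}
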